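\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\EL}{\mathcal{E}\otimes\mathcal{L}^d}
\newcommand{\RH}{\R H^0(\X,\EL)}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
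\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}

\title{Random real algebraic hypersurfaces of small volume:\\ symmetry breaking, Plateau's problem and large deviations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The real zero set of a Kostlan polynomial of degree $d$ on $\R P^n$ typically has volume of order $\sqrt d$. For $n\geq2$, we describe it conditionally on the large deviation event that its volume is at most $\epsilon\sqrt d$, with $\epsilon$ small. In even degree the sign symmetry is spontaneously broken: one sign fills most of the space, and all the components of the zero set are microscopic. In odd degree the zero set consists of an almost flat hyperplane and of microscopic components. More generally, in the complex Fubini--Study model on any real projective manifold of dimension at least $2$, the macroscopic part of the conditioned hypersurface almost minimizes area in its homology class. This variational principle persists under macroscopic constraints. For the exponentially tilted model, we prove a Large Deviation Principle whose rate function is the excess area.
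\end{abstract}

\begin{description}
\item[Keywords:] Kostlan polynomials, Complex Fubini--Study model, Large deviations, Symmetry breaking, Minimal hypersurfaces.
\item[Mathematics Subject Classification 2020:] 14P25, 32A25, 49Q05, 60F10, 60G60, 82B26.
\end{description}

\tableofcontents

\section{Introduction}

\paragraph{Kostlan polynomials.}
A \emph{Kostlan polynomial} of degree $d$ in $n+1$ variables is the random form $\sum_{|I|=d}a_I\binom dI^{1/2}X^I$, where the $a_I$ are independent standard Gaussian variables. Its zero set $Z_d\subset\R P^n$ has mean volume $\sqrt d\,\Vol(\R P^{n-1})$, see~\cite{Kos}. By Crofton's formula, $\Vol(Z_d)/\Vol(\R P^{n-1})$ is the average number of real roots of the polynomial on a line. For $n=1$, Ancona and Letendre~\cite{AL} obtained the asymptotics of all the central moments of this variable. They conjectured the analogous result in higher dimension, and noted that large deviations were beyond the reach of their estimates. The moments of Kostlan zero sets in every dimension were later computed by Ancona, Gass, Letendre and Stecconi~\cite{AGLS}. The typical behavior is thus well understood: $Z_d$ equidistributes, with Gaussian fluctuations.

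In this paper, we ask what $Z_d$ looks like on the large deviation event $\{\Vol(Z_d)\leq\epsilon\sqrt d\}$. This event leaves room for macroscopic components whose volume diverges with $d$. We prove that, if $n\geq2$ and $\epsilon$ is small, they do not occur. If $d$ is even, the polynomial chooses a sign, like a ferromagnet at low temperature, and its zero set breaks into microscopic bubbles. If $d$ is odd, topology forces one component to be macroscopic. We show that it is almost a hyperplane, and that its volume is almost $\Vol(\R P^{n-1})$. Both facts are instances of a general principle: a random real hypersurface of small volume solves Plateau's problem.

\paragraph{Framework and background.}
Let $\X$ be a complex projective manifold of dimension $n\geq2$, with a real structure whose real locus $M$ is non-empty. Let $\mathcal E$ and $\mathcal L$ be real Hermitian holomorphic line bundles over $\X$, with $\mathcal L$ positive. The curvature of $\mathcal L$ defines a K\"ahler metric $g$. We normalize it as in~\cite{AL}, so that $\R P^n$ is the quotient of the unit sphere when $\mathcal L=\mathcal O(1)$.

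Let $s_d$ be a standard Gaussian vector in the space $\RH$ of real holomorphic sections, for the $L^2$-inner product, and let $Z_d=s_d^{-1}(0)\cap M$. For large $d$, almost surely $s_d$ vanishes transversally and $Z_d$ is a smooth closed hypersurface. Kostlan polynomials correspond to $\X=\mathbb CP^n$, $\mathcal L=\mathcal O(1)$ and $\mathcal E$ trivial. The following is proved in~\cite{Let16,Let19,LP}.

\begin{thm}[Letendre, Letendre--Puchol]
As $d\to+\infty$, we have $\E[\Vol(Z_d)]\sim\sqrt d\,\frac{\Vol(\mathbb S^{n-1})}{\Vol(\mathbb S^n)}\Vol(M)$, and the variance of $\Vol(Z_d)$ is of order $d^{1-\frac n2}$.
\end{thm}

The class $\alpha\in H_{n-1}(M;\mathbb Z/2)$ of $Z_d$ is dual to the first Stiefel--Whitney class of the real line bundle $\R(\EL)\to M$. It depends only on the parity of $d$. \emph{We fix this parity throughout the paper.} We denote by $\cH$ the set of smooth closed hypersurfaces of $M$ in the class $\alpha$, possibly empty or disconnected. They are exactly the zero sets of the transverse smooth sections of $\R(\EL)$.

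\begin{dfn}[Flat distance and area]
The \emph{flat distance} $\cF(\Sigma,\Sigma')$ between $\Sigma,\Sigma'\in\cH$ is the least volume of a region bounded by $\Sigma+\Sigma'$ modulo $2$. Equivalently, it is the least volume of $\{ff'<0\}$, where $f$ and $f'$ are transverse sections defining $\Sigma$ and $\Sigma'$. We denote by $\cZ$ the completion of $(\cH,\cF)$, and we call its elements \emph{cycles}. For $Z\in\cZ$ and $\cU\subset\cZ$, we set:
\[
\Area(Z)=\lim_{r\to0}\ \inf\{\Vol(\Sigma)\mid\Sigma\in\cH,\ \cF(\Sigma,Z)<r\},\qquad \m(\cU)=\inf_{\cU}\Area.
\]
A Borel set $\cU\subset\cZ$ is \emph{regular} if $\m(\mathring{\cU})=\m(\overline{\cU})<+\infty$.
\end{dfn}

The space $\cZ$ is the usual space of flat cycles modulo $2$ in the class $\alpha$, and $\Area$ is the mass, or perimeter. Its sublevel sets are compact, by the compactness theorem for sets of finite perimeter~\cite[Chap.~12]{Mag} applied in local trivializations. The set $\cU=\cZ$ is regular, and minimizing $\Area$ on it is the homological Plateau problem.

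\paragraph{Main results.}
A connected component of $Z_d$ is called \emph{microscopic} if its diameter in $M$ is at most $\frac{\ln d}{\sqrt d}$. Assume first that $\alpha=0$. Then $\R(\EL)$ is trivial, and the sign of $s_d$ makes sense in a trivialization. Without conditioning, each sign typically occupies about half of $M$.

\begin{thm}[Symmetry breaking]\label{thm sym}
Assume that $\alpha=0$. For every $\delta>0$ there exists $\epsilon>0$ such that, uniformly in $v\in[0,\epsilon\sqrt d]$, the following holds with probability $1-O(d^{-1})$ conditionally on $\{\Vol(Z_d)\leq v\}$. All the components of $Z_d$ are microscopic and, outside a set of volume at most $\delta$, the sign of $s_d$ is constant on each component of $M$.
\end{thm}

Our main result deals with any class $\alpha$, and allows for a macroscopic constraint.

\begin{thm}[Variational principle]\label{thm main}
Let $\cU\subset\cZ$ be regular and let $\delta>0$. There exist $\epsilon>0$ and $d_0$ with the following property. Let $d\geq d_0$ and $v\leq\epsilon\sqrt d$ be such that the event
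\[
\{Z_d\in\cU\ \text{ and }\ \Vol(Z_d)\leq v\}
\]
has positive probability, which is the case if $v\geq\m(\cU)+\delta$. Conditionally on this event, with probability at least $1-\exp(-d^{\frac{n-1}2})$, there is a union $\Gamma\in\cH$ of components of $Z_d$ such that:
\begin{enumerate}
\item $\Vol(\Gamma)\leq\m(\cU)+\delta$, whereas $\Vol(Z_d)\geq v-\delta$;
\item all the components of $Z_d\setminus\Gamma$ are microscopic;
\item $\Gamma$ and $Z_d$ are within flat distance $\delta$ of a minimizer of $\Area$ on $\overline{\cU}$.
\end{enumerate}
\end{thm}

In particular, conditionally on having volume $o(\sqrt d)$, the hypersurface $Z_d$ converges in probability to the set of area-minimizing cycles of its homology class. The control of $\Gamma$ goes beyond the flat distance: its actual volume is almost minimal. For Kostlan polynomials the minimizers are explicit.

\begin{cor}[Kostlan polynomials]\label{cor kostlan}
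Let $Z_d\subset\R P^n$ be the zero set of a Kostlan polynomial, with $n\geq2$, conditioned on $\Vol(Z_d)\leq v_d$, where $v_d\to+\infty$ and $v_d=o(\sqrt d)$.
\begin{enumerate}
\item Along odd degrees, $Z_d$ converges in distribution in $\cZ$ to a uniformly distributed hyperplane. The volume of its homologically non-trivial component tends to $\Vol(\R P^{n-1})$ in probability.
\item Along even degrees, the proportion of $\R P^n$ on which the polynomial is positive converges in distribution to $\frac12(\delta_0+\delta_1)$.
\item Along even degrees, condition moreover this proportion to lie in $[\tau,1-\tau]$, where $0<\tau<\frac12$. Then $Z_d$ converges in probability to the set of quadrics which read $X_0^2+\dots+X_k^2=c\,(X_{k+1}^2+\dots+X_n^2)$ in some orthonormal coordinates, with $0\leq k<n$ and $c>0$.
\end{enumerate}
\end{cor}

We also compute the cost of the other macroscopic shapes, in the exponentially tilted model. For $\beta>0$, let $\P_{d,\beta}$ be the probability measure whose density with respect to the distribution of $s_d$ is proportional to $\exp\big(-\beta d^{\frac{n-1}2}\Vol(Z_d)\big)$.

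\begin{thm}[Large Deviation Principle]\label{thm ldp}
For every Borel set $\cU\subset\cZ$, we have:
\[
\m(\cZ)-\m(\mathring\cU)\leq\liminf_{\beta,d\to+\infty}\frac{\ln\P_{d,\beta}(Z_d\in\cU)}{\beta d^{\frac{n-1}2}}\leq\limsup_{\beta,d\to+\infty}\frac{\ln\P_{d,\beta}(Z_d\in\cU)}{\beta d^{\frac{n-1}2}}\leq\m(\cZ)-\m(\overline\cU),
\]
where no relation between $\beta$ and $d$ is assumed.
\end{thm}

For $\beta\gg\sqrt d$, the tilt dominates the Gaussian weight and one expects such a statement from Laplace's method. The point is that $\beta$ may diverge arbitrarily slowly. For instance, a given ball of $\cZ$ has probability at least $\exp(-O(d^{\frac{n-1}2}))$ for every large \emph{fixed} $\beta$. A cost of surface order is the signature of phase coexistence.

\paragraph{About the proofs.}
The conditioning event has probability at most $\exp(-cd^{\frac n2})$, see Lemma~\ref{lem ratio}, while macroscopic shapes compete at the smaller exponential order $d^{\frac{n-1}2}$. We therefore compare probabilities directly, by a surgery in the spirit of Peierls' argument~\cite{Pei}. It erases the large components of $Z_d$ and draws a prescribed hypersurface $\Sigma$ in their place, at a cost which is exponential in the volumes erased and drawn (Proposition~\ref{prop surgery}).

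The difficulty is that a holomorphic section cannot be modified locally. Any modification is felt everywhere, and it may create new zeros wherever the section is almost singular. Moreover, we know nothing a priori about the size or the transversality of the conditioned section. We deal with this by growing a cluster around the large components. It absorbs the places where the section is large, as well as the almost singular places and the zeros that the surgery could disturb. We then perform the surgery on the whole cluster, and the rarity of what has been absorbed pays for the additional cost. The surgery frees some volume, which can be spent on bubbles at many different places. When $\epsilon$ is small, the entropy of these bubbles exceeds the cost of the surgery.

Several ingredients are classical. Barriers, the stability of transverse zero sets and negative moments of the $1$-jet come from the work of Nazarov and Sodin~\cite{NS09,NS16}. Gayet and Welschinger~\cite{GW14} brought barriers to the present model. Our splitting of $s_d$ into independent pieces is a form of the white noise representation, used for instance in~\cite{NS11}. The treatment of large values is inspired by Ruelle's superstability estimates~\cite{Rue}, and the insertion of bubbles by Kesten's pattern theorem~\cite{Kes}.

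\paragraph{Fixed density.}
In Theorem~\ref{thm main}, the precision $\delta$ tends to $0$ with $\epsilon$. We do not prove exact convergence for fixed $\epsilon$, and we do not locate the density at which symmetry breaking sets in. By analogy with the Ising model, we expect an isotropic surface tension to exist, which suggests the following.

\begin{conj}
For every small enough fixed $\epsilon>0$, conditionally on $\Vol(Z_d)\leq\epsilon\sqrt d$, the flat distance from $Z_d$ to the set of area-minimizing cycles tends to $0$ in probability.
\end{conj}

\paragraph{Other related works.}
Rare events for real algebraic hypersurfaces have mostly been studied through upper bounds on their probability. See~\cite{Anc,DL,GW11} for hypersurfaces with rich topology, and~\cite{AGLS,AL,LP} for deviations of the volume. We are not aware of an earlier description of a random real hypersurface conditioned on a deviation of its volume. For the complex zeros of the Gaussian entire function, the configuration conditioned on a hole was found by Ghosh and Nishry~\cite{GN}. It is governed by a logarithmic energy.

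For the Ising model, large deviations of surface order are described by the Wulff construction~\cite{Bod,CP,DKS}, which gives exact results at fixed temperature. It relies on the Markov property and on correlation inequalities or cluster expansions. Our proof uses none of these. The deterministic counterpart of Theorem~\ref{thm ldp} is the convergence of the Allen--Cahn energy to the perimeter~\cite{Mod}.

\paragraph{Organization of the paper.}
Section~\ref{sec framework} sets up the microscopic description of the model. In Section~\ref{sec surgery} we prove the surgery estimate. In Section~\ref{sec proofs} we deduce from it Theorems~\ref{thm sym}, \ref{thm main} and~\ref{thm ldp}, and Corollary~\ref{cor kostlan}.

\section{Framework and background}\label{sec framework}

We recall the Bergman kernel estimates in Section~\ref{subsec setting}, and we use them in Section~\ref{subsec pieces} to split the random section into independent pieces. Section~\ref{subsec condition} deals with quantitative transversality. In Section~\ref{subsec barrier} we build sections with prescribed zeros.

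\subsection{Geometric setting}\label{subsec setting}

From now on $d$ is large and $\lambda=\sqrt d$. The letters $C$ and $c$ denote positive constants that depend only on $(\X,\mathcal E,\mathcal L)$ and may change from line to line. Distances, derivatives and integrals refer to the \emph{rescaled metric} $d\cdot g$. Only $\Vol$, $\Area$ and $\cF$ still refer to $g$. The rescaled volume of a hypersurface is $|\Sigma|=\lambda^{n-1}\Vol(\Sigma)$.

Let $\rho$ be the geodesic distance on each component of $M$. Between points of different components, we define $\rho$ to be the largest diameter of a component. This distance is comparable to the one induced by $\X$, uniformly in $d$. Its closed balls are denoted by $B(x,r)$. Each of them is either $M$ or a geodesic ball in one component.

We fix a maximal $1$-separated set $\Lambda\subset M$, so that the unit balls centered on $\Lambda$ cover $M$. For $x\in\Lambda$ and $r\geq1$, the cardinality $\#(B(x,r)\cap\Lambda)$ is at most $Cr^n$, and at least $cr^n$ if $r\leq\lambda$. For $S\subset\Lambda$, we set $S^r=\{x\in\Lambda\mid\rho(x,S)\leq r\}$.

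Sections of $\R(\EL)$ are read as functions in local unit frames, which are unique up to sign. We write $[f](z)=\sum_{j\leq2}|\nabla^jf(z)|$. We equip $\RH$ with the norm $\|f\|^2=\pi^{-n}\int_\X|f|^2$. We let $s=(\pi/d)^{\frac n2}s_d$, which is a standard Gaussian vector for this norm, and $Z=Z_d$. The reproducing kernel $K$ is the normalized Bergman kernel. Its restriction to $M\times M$ is the covariance of $s$.

\begin{thm}[Ma--Marinescu]\label{thm bergman}
There exists $c>0$ such that, for each $j\in\mathbb N$, the derivatives of order $j$ of $K$ at $(x,y)\in\X^2$ are $O(e^{-c\operatorname{dist}(x,y)})$, uniformly in $x$, $y$ and $d$. Moreover, in normal coordinates around a point of $M$, the restriction of $K$ to $M\times M$ converges to $e^{-|x-y|^2/2}$ as $d\to+\infty$. This convergence holds with all derivatives on bounded sets, uniformly in the base point.
\end{thm}

These are \cite[Theorem~1]{MM15} and a case of \cite[Theorem~4.2.1]{MM07}. See~\cite[Section~3]{Let19} for the real setting.

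The hypothesis $n\geq2$ enters through the following fact. A connected closed hypersurface $\Sigma$ of diameter $r\leq\ln d$ lies in an almost Euclidean ball. By the Jordan--Brouwer Theorem and the divergence formula,
\begin{equation}\label{eq filling}
\text{$\Sigma$ bounds a region of volume at most $Cr|\Sigma|$.}
\end{equation}

\subsection{Decomposition into independent pieces}\label{subsec pieces}

\begin{lem}\label{lem pieces}
There exists $c_0\in(0,1)$, independent of $d$, such that one can write $s=\sum_{x\in\Lambda}\xi_x$, where the $\xi_x$ are independent centered Gaussian vectors in $\RH$ and the variables
\[
w_x=\sup_{z\in M}\ e^{4c_0\rho(x,z)}[\xi_x](z)
\]
satisfy $\E[e^{c_0w_x^2}]\leq2$.
\end{lem}

\begin{proof}
Let $(\X_x)_{x\in\Lambda}$ be the Voronoi partition of $\X$ associated with $\Lambda$. The quadratic forms $f\mapsto\pi^{-n}\int_{\X_x}|f|^2$ add up to $\|f\|^2$, and we take them as the variances of the $\xi_x$. If $y\in\X_x$ and $z\in M$, then $\operatorname{dist}(x,z)\leq2\operatorname{dist}(y,z)+1$. Hence Theorem~\ref{thm bergman} gives, for $j\leq n+2$:
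\[
\E\big[|\nabla^j\xi_x(z)|^2\big]=\pi^{-n}\int_{\X_x}|\nabla_z^jK(y,z)|^2\,dy\leq Ce^{-c\rho(x,z)}.
\]
By the Sobolev inequality on unit balls, $w_x^2\leq C\sum_{j\leq n+2}\int_Me^{8c_0\rho(x,\cdot)}|\nabla^j\xi_x|^2$. If $8c_0\leq c/2$, the right-hand side is a non-negative quadratic form in a Gaussian vector, with mean at most $C$. The exponential moment bound follows for $c_0$ small enough.
\end{proof}

We also choose $c_0$ so small that, on $M\times M$, the derivatives of $K$ of order at most $2$ are bounded by $Ce^{-4c_0\rho}$. We work on the probability space of the $\xi_x$. For $S\subset\Lambda$, we set $W(S)=\sum_{x\in S}w_x^2$.

\subsection{Condition numbers}\label{subsec condition}

\begin{dfn}[Local quantities and action]
For $y\in\Lambda$, we set:
\[
H_y=1+\max_{B(y,4)}[s],\qquad q_y=\frac{H_y}{\min_{B(y,3)}(|s|+|\nabla s|)}\geq1,\qquad v_y=\min\big(1,|Z\cap B(y,3)|\big).
\]
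We say that $y$ is \emph{nodal} if $Z$ meets $B(y,2)$. The \emph{action} of $S\subset\Lambda$ is $\cA(S)=W(S)+\sum_{y\in S}\ln q_y$.
\end{dfn}

\begin{lem}\label{lem local}
If $y$ is nodal, then $v_y\geq cq_y^{1-n}$. Moreover, let $y\in\Lambda$ and let $p$ be a section such that $[p]\leq\frac1{2q_y}$ on $B(y,4)$. Then the zero set of $s+p$ in $B(y,1)$ is empty unless $y$ is nodal. Its volume and its curvature are at most $Cq_y$, and $|\nabla(s+p)|\geq\frac1{2q_y}$ on it.
\end{lem}

\begin{proof}
On $B(y,3)$, the function $f=(s+p)/H_y$ satisfies $[f]\leq2$ and $|f|+|\nabla f|\geq\frac1{2q_y}$. This bounds the gradient and the curvature on its zero set. By the Implicit Function Theorem, in a ball of radius $c/q_y$ centered at a zero, this set is a graph of slope at most $1$. Its volume there is of order $q_y^{1-n}$. Taking $p=0$ gives the bound on $v_y$. Covering the zero set with $Cq_y^n$ such balls gives the upper bound on the volume.

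If $s+p$ vanishes at $z\in B(y,1)$, then $|s(z)|\leq\frac{1}{2q_y}$. On the part of $B(y,3)$ where this inequality holds, we have $|\nabla s|\geq\frac1{2q_y}$. So the line of steepest descent of $|s|$ starting at $z$ reaches $Z$ within length $1$, and $y$ is nodal.
\end{proof}

The next lemma shows that a large action is unlikely, even if we freeze the pieces far from $S$.

\begin{lem}\label{lem action}
There exist $\kappa\in(0,1)$ and $R_0$, depending only on $(\X,\mathcal E,\mathcal L)$, with the following property. Let $S\neq\emptyset$ and $N\supset S^{R_0}$ be deterministic subsets of $\Lambda$. On the event that $w_x\leq e^{c_0\rho(x,S)}$ for all $x\notin N$, we have:
\[
\E\big[e^{\kappa\cA(S)}\ \big|\ (\xi_x)_{x\notin N}\big]\leq C^{\#N}.
\]
\end{lem}

\begin{proof}
On this event, $H_y\leq C+C\sum_{x\in N}w_xe^{-4c_0\rho(x,y)}$ for all $y\in S$. Hence $\sum_{y\in S}\ln H_y\leq C(\#N+W(N))$.

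Let $I_y=\int_{B(y,4)}(|s|+|\nabla s|)^{-n-\frac12}$. We have $|s|+|\nabla s|\leq2H_y/q_y$ on the ball of radius $1/q_y$ around the point where the minimum defining $q_y$ is attained. Thus $I_y\geq cq_y^{1/2}H_y^{-n-1/2}$, and:
\begin{equation}\label{eq action}
\cA(S)\leq C\big(\#N+W(N)\big)+2\sum_{y\in S}\ln(1+I_y).
\end{equation}

By Theorem~\ref{thm bergman}, the variance of the $1$-jet of $s$ at a point tends to the identity. By the off-diagonal decay, there is a constant $r_1$ such that the joint variance of the $1$-jets at any $r_1$-separated points $z_1,\dots,z_k$ is at least $\frac34\mathrm{Id}$. Assume that these points are within distance $4$ of $S$. The pieces indexed by $\Lambda\setminus N$ contribute to the block $(i,j)$ of this variance at most:
\[
C\sum_{x\notin N}e^{-4c_0(\rho(x,z_i)+\rho(x,z_j))}\leq Ce^{-c_0R_0}e^{-c_0\rho(z_i,z_j)}.
\]
For $R_0$ large, the conditional variance is therefore at least $\frac12\mathrm{Id}$, and the conditional density of the $k$ jets is at most $C^k$.

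The function $\zeta\mapsto|\zeta|^{-n-\frac12}$ on $\R^{n+1}$ is the sum of a bounded function and an integrable one. Expanding the product, we see that $\prod_{y\in Y}(1+I_y)$ has conditional expectation at most $C^{\#Y}$ for every $(r_1+8)$-separated set $Y\subset S$. Since $S$ can be partitioned into at most $C$ such sets, the result follows from~\eqref{eq action}, Lemma~\ref{lem pieces} and H\"older's inequality.
\end{proof}

\subsection{Barriers}\label{subsec barrier}

A closed hypersurface has \emph{reach} at least $r$ if its normal exponential map embeds the normal vectors of length less than $r$. The empty hypersurface has infinite reach.

\begin{lem}\label{lem barrier}
Let $\gamma\in(0,1)$. The following holds if $a>0$ is small enough and $d$ is large enough, depending on $a$. Let $\Sigma$ have reach at least $1/a$, and let $U\subset M$ be an open set containing its $2/a$-neighborhood. Let $\theta$ be a continuous unit section of $\R(\EL)$ over $U\setminus\Sigma$ that changes sign across $\Sigma$. Let $u:M\to(0,+\infty)$ be such that $\ln u$ is $a$-Lipschitz, and set:
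\[
b=\int_UK(\cdot,y)\,\theta(y)u(y)\,dy\ \in\RH.
\]
\begin{enumerate}
\item We have $[b]\leq Cu$ and $\|b\|^2\leq C\int_Mu^2$. Moreover, $|\langle f,b\rangle|\leq\int_M|f|u$ for all $f\in\RH$.
\item If $B(z,1/a)\subset U$ and $\rho(z,\Sigma)\geq1$, then $\theta(z)b(z)\geq u(z)$.
\item Let $e$ be a section such that $[e]\leq au$ on the tube $\{\rho(\cdot,\Sigma)\leq1\}$. In this tube, $b+e$ vanishes transversally, exactly on a normal graph over $\Sigma$. The volume element of this graph is between $1-\frac\gamma2$ and $1+\frac\gamma2$ times that of $\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
We take $a\leq c_0$. The first item follows from the decay of $K$, the reproducing property and Schur's test.

Let $B(z,1/a)\subset U$. The points outside $B(z,r)$ contribute at most $Ce^{-c_0r}u(z)$ to $b(z)$ and $\nabla b(z)$. Fix $r$, and let $a\to0$ with $d$ large. On $B(z,r)$, the ratio $u/u(z)$ tends to $1$, and $K$ tends to the Gaussian kernel. Since the reach diverges, $\Sigma\cap B(z,2r)$ is empty or $\mathcal C^1$-close to a piece of hyperplane. Now, the convolution of $e^{-|y|^2/2}$ with the sign of $y_1$ on $\R^n$ is $\Phi(y_1)$, where:
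\[
\Phi(t)=(2\pi)^{\frac{n-1}2}\int_{-t}^te^{-x^2/2}\,dx.
\]
Letting $r\to+\infty$, we obtain $\theta b/u=\Phi(\rho(\cdot,\Sigma))+o(1)$, uniformly in $z$ and in all the data. Since $\Phi(1)>2$, this proves the second item.

In the tube, let $t$ be the local signed distance to $\Sigma$ which has the sign of $\theta$. The same argument gives $(b+e)/u=\Phi(t)+o(1)$ and $\nabla(b+e)/u=\Phi'(t)\nabla t+o(1)$. Since $\Phi'\geq2$ on $[-1,1]$, each normal segment contains exactly one zero. These zeros form a graph of height and slope $o(1)$.
\end{proof}

\section{The surgery estimate}\label{sec surgery}

This section is devoted to Proposition~\ref{prop surgery}, from which all our results follow. We state it in Section~\ref{subsec statement}. We build the cluster in Section~\ref{subsec cluster}, and we bound the number of possible clusters in Section~\ref{subsec counting}. The surgery is performed in Section~\ref{subsec modif}, and its cost is computed in Section~\ref{subsec cost}.

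\subsection{Statement of the estimate}\label{subsec statement}

\begin{prop}[Surgery estimate]\label{prop surgery}
There exists $C_0$ such that, for every $\gamma\in(0,\frac12)$, there are $a\in(0,\gamma]$ and $C_*>0$ for which the following holds when $d$ is large enough. For every $\Sigma\in\cH$ of reach at least $1/a$, there is a random union $\Gamma$ of components of $Z$ with the following properties.
\begin{enumerate}
\item The components of $Z\setminus\Gamma$ are microscopic, $\Gamma\in\cH$ and $\cF(Z,\Gamma)\leq C_0\gamma$.
\item For all $t\in\R$ and $i\in\mathbb N$,
\begin{equation}\label{eq surgery}
\E\Big[e^{\varrho(\Gamma)}\mathbf 1_{|Z|\leq t,\ \lfloor|\Gamma|\rfloor=i}\Big]\leq e^{C_*(1+i+|\Sigma|)}\ \P\Big(|Z|\leq t-(1-\gamma)i+(1+\gamma)|\Sigma|,\ Z\in\cN(\Sigma)\Big).
\end{equation}
\end{enumerate}
Here $\varrho(\Gamma)$ is the largest diameter of a component of $\Gamma$, with $\varrho(\emptyset)=0$. The set $\cN(\Sigma)$ consists of the $Z'\in\cH$ such that $\cF(Z',\Sigma)\leq C_0\gamma$ and, for each component $\Sigma'$ of $\Sigma$, the part of $Z'$ within distance $1$ of $\Sigma'$ has volume at least $|\Sigma'|/2$.
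\end{prop}

Given $\gamma$, we choose four parameters, in the following order.
\begin{itemize}
\item The number $a\leq\min(\gamma,c_0/2)$ is given by Lemma~\ref{lem barrier}. We set $L=12/a$.
\item The threshold $T\geq1$ is large, depending on $\gamma$ and $a$.
\item The integer $R\geq\max(T,R_0,10)$ is such that $T(R+r)^n\leq e^{2c_0r/3}$ for all $r\geq R$.
\item The threshold $Q$ is large, depending on all the above. In particular $\ln Q\geq TR^n$. We set $r_0=L\ln Q$.
\end{itemize}
Constants $C_a$ may depend on $\gamma$ and $a$. Constants $C_R$ may also depend on $T$ and $R$, and constants $C_Q$ on all the parameters. None of them depends on $d$, $\Sigma$, $t$ or $i$.

\subsection{Construction of the cluster}\label{subsec cluster}

Let $Z^{>\ell}$ be the union of the components of $Z$ of diameter larger than $\ell$. Let $\ell_*$ be the least integer $\ell\geq0$ such that either $|Z^{>\ell}|\geq\gamma e^{-\ell}\lambda^n$ or $\ell=\lfloor\ln d\rfloor$. We set $\Gamma_0=Z^{>\ell_*}$. By~\eqref{eq filling}, any union of components of $Z\setminus\Gamma_0$ bounds, modulo $2$, a region of volume at most:
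\begin{equation}\label{eq small components}
C\sum_{\ell<\ell_*}(\ell+1)|Z^{>\ell}|\leq C\gamma\lambda^n.
\end{equation}
So the first item of Proposition~\ref{prop surgery} holds for any union of components $\Gamma\supset\Gamma_0$.

If $\Sigma=\Gamma_0=\emptyset$, we set $\Gamma=\emptyset$. In this case $Z\in\cN(\Sigma)$, so that the contribution to the left-hand side of~\eqref{eq surgery} is at most the probability on the right-hand side. From now on we assume that $\Sigma\cup\Gamma_0\neq\emptyset$.

Let $D$ consist of the points of $\Lambda$ within distance $1$ of $\Sigma$, together with one fixed point of $\Lambda$ in each component of $M$. The bound on the reach gives $c|\Sigma|\leq\#D\leq C(1+|\Sigma|)$ and $|\Sigma|\leq Ca\lambda^n$. It also gives $|\Sigma|\geq1$ if $\Sigma\neq\emptyset$. We set:
\[
S_0=D\cup\{y\in\Lambda\mid\rho(y,\Gamma_0)\leq1\}\qquad\text{and}\qquad V(S)=|\Sigma|+\sum_{y\in S}v_y.
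\]
Either $\Sigma\neq\emptyset$ or $S_0$ contains a nodal point. By Lemma~\ref{lem local}, for all $S\supset S_0$ we get:
\begin{equation}\label{eq V}
ce^{-n\cA(S)}\leq V(S_0)\leq V(S)\leq C\#S.
\end{equation}

\begin{dfn}[Cluster]
A \emph{heavy ball} is a set $B=B(x,r)\cap\Lambda$ with $x\in\Lambda$, $r\geq R$ and $W(B)\geq Tr^n$. Starting from $S=S_0$, we apply the following rules in some fixed order, as long as one of them enlarges $S$.
\begin{enumerate}
\item[(G1)] Add to $S$ a heavy ball $B$ such that $\rho(B,S)\leq3$.
\item[(G2)] Add to $S$ a point $y\in\Lambda$ such that $q_y\geq Q$ and $\rho(y,S)\leq L\ln q_y$.
\item[(G3)] Add to $S$ a nodal point $y$ such that $\rho(y,S)\leq2r_0+L\ln_+\frac{\#S}{V(S)}$.
\end{enumerate}
The \emph{cluster} is the final set $S$. We set $\Gamma=Z\cap\{\rho(\cdot,S)\leq1\}$ and $U=\{\rho(\cdot,S)<2r_0-1\}$.
\end{dfn}

Each point of $Z$ is within distance $1$ of a nodal point. By (G3), this nodal point is either in $S$ or at distance more than $2r_0$ from $S$. Hence $Z\cap U=\Gamma$, and $\Gamma$ is a union of components of $Z$ containing $\Gamma_0$. Moreover:
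\begin{equation}\label{eq Gamma}
\sum_{y\in S}v_y\leq C|\Gamma|\qquad\text{and}\qquad\varrho(\Gamma)\leq2\#S.
\end{equation}
We now fix $i,j\in\mathbb N$ and work on the event that $\lfloor|\Gamma|\rfloor=i$ and $\lfloor\cA(S)\rfloor=j$. We write $\cV=1+i+|\Sigma|$ and $P=S^{3R}$.

\begin{lem}\label{lem cluster}
For all $x\in\Lambda$ and all $z\in M$ such that $\rho(z,S)\geq2$, we have:
\begin{equation}\label{eq tempered}
w_x^2\leq T\big(R+\rho(x,z)+\rho(z,S)\big)^n.
\end{equation}
In particular,
\begin{equation}\label{eq tempered 2}
w_x\leq e^{c_0\rho(x,S)/3}\qquad\text{if }\rho(x,S)\geq R.
\end{equation}
Moreover, there is a constant $C_1\geq1$, depending on all the parameters, such that $\Theta=j+C_1\cV$ satisfies:
\begin{equation}\label{eq budget}
\#P\leq C\,\frac\Theta T\qquad\text{and}\qquad W(S^r)\leq C\,\Theta\Big(\frac rR\Big)^n\quad\text{for all }r\geq R.
\end{equation}
\end{lem}

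\begin{proof}
Let $\partial S=S^3\setminus S$. By (G1), no heavy ball is centered on $\partial S$. Let $\rho(z,S)\geq2$. Since $S$ meets every component of $M$, there is a minimizing geodesic from $z$ to $S$. Its point at distance $2$ from $S$ is within distance $1$ of some $x'\in\partial S$, and $\rho(z,x')\leq\rho(z,S)$. The ball of center $x'$ and radius $R+\rho(x,z)+\rho(z,S)$ contains $x$ and is not heavy. This gives~\eqref{eq tempered}, and taking $z=x$ gives~\eqref{eq tempered 2}.

Every point of $S$ lies in a heavy ball contained in $S$, or satisfies $q_y\geq Q$, or is nodal with $q_y<Q$, or lies in $D$. We bound the $3R$-neighborhoods of these four sets. By Vitali's covering lemma, the first one has at most $CW(S)/T$ points. The second one has at most $CR^n\cA(S)/\ln Q\leq C\cA(S)/T$ points. By Lemma~\ref{lem local} and~\eqref{eq Gamma},
\begin{equation}\label{eq nodal count}
\#\{y\in S\mid y\text{ is nodal and }q_y<Q\}\leq CQ^{n-1}|\Gamma|.
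\end{equation}
So the last two have at most $C_Q\cV$ points. This proves the bound on $\#P$.

Let $X$ be a maximal $R$-separated subset of $\partial S$. The sets $B(x,R/3)\cap\Lambda$ with $x\in X$ are disjoint and contained in $P$, so that $\#X\leq CR^{-n}\#P$. The balls $B(x,2r)$ with $x\in X$ cover $S^r\setminus S$ and are not heavy. Hence $W(S^r)\leq W(S)+CT(r/R)^n\#P$, and we conclude using $W(S)\leq\cA(S)\leq\Theta$.
\end{proof}

\subsection{Counting the clusters}\label{subsec counting}

The cluster is not connected in general, since (G2) and (G3) may add remote points. We check that the entropy of these points is small compared with the action. Recall that $\kappa$ was defined in Lemma~\ref{lem action}.

\begin{lem}\label{lem counting}
Given $i$ and $j$, the cluster takes at most $\exp(\frac\kappa4\Theta+C_Q\cV)$ values.
\end{lem}

\begin{proof}
Let $\varpi(x,y)=c_1(1+\rho(x,y))^{-n-1}$, where $c_1>0$ is such that $\sum_{y\in\Lambda}\varpi(x,y)\leq\frac14$ for all $x$. Consider the rooted forests with vertices in $\Lambda$ in which every point of $D$ is a root. We give weight $\varpi(x,y)$ to an edge $xy$, and weight $(1+i)/\#\Lambda$ to a root outside $D$. The weight of a forest is the product of these weights. By \emph{cost} we mean minus the logarithm of the weight.

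The trees with a given root have total edge weight at most $2$. This follows by induction on their depth, since $\prod_y(1+2\varpi(x,y))\leq e^{1/2}$. So the total weight of all the forests is at most $2^{\#D}e^{2(1+i)}\leq e^{C\cV}$. It is therefore enough to span each possible cluster $S$ by a forest of cost at most $\frac\kappa4\Theta+C_Q\cV$. We build this forest along with $S$.

\subparagraph*{The initial set.}
Join two points of $S_0$ when their distance is at most $3$. Each component of this graph that avoids $D$ has at least $c(1+\ell_*)$ vertices, and we choose one root in it. By definition of $\ell_*$, such a root costs at most $C_a(1+\ell_*)$. Hence $S_0$ is spanned at cost at most $C_a\#S$.

\subparagraph*{Rules (G1) and (G2).}
A heavy ball is either $\Lambda$ or is connected by steps of length at most $3$, as one sees by moving towards its center. In both cases, the new points can be attached by edges of length at most $3$, at cost at most $C$ each. A point added by (G2) is attached at cost at most $C+C\ln(1+L\ln q_y)$. If $Q$ is large, this is at most $\frac\kappa{20}\ln q_y$.

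\subparagraph*{Rule (G3).}
Let $y$ be added by (G3). Let $V_y^-$ and $V_y^+=V_y^-+v_y$ be the values of $V$ just before and just after this step. With $S$ the final cluster, we can attach $y$ at cost at most:
\[
C\ln(2+2r_0+L)+(n+1)\ln\Big(1+\ln_+\frac{\#S}{V_y^-}\Big).
\]
If $q_y\geq Q$ and $Q$ is large, the first term is at most $\frac\kappa{20}\ln q_y$. By~\eqref{eq nodal count}, its sum over the other points is at most $C_Q\cV$. For the second term, we use that $\ln X\leq X$ for $X>0$, and that $\ln(1+X)\leq\eta X+\ln\frac1\eta$ for $X\geq0$ and $\eta\in(0,1)$. This yields:
\[
\ln\Big(1+\ln_+\frac{\#S}{V_y^-}\Big)\leq\eta\ln\frac1{v_y}+v_y\Big(1+\ln_+\frac{\#S}{V_y^+}\Big)^{\frac1\eta}+\eta\ln\frac{V_y^+}{V_y^-}+\ln\frac1\eta.
\]
We sum over $y$. By Lemma~\ref{lem local}, $\sum\ln\frac1{v_y}\leq n\cA(S)+C\#S$. The intervals $(V_y^-,V_y^+)$ are disjoint and contained in $[V(S_0),V(S)]$. Hence~\eqref{eq V} gives $\sum\ln\frac{V_y^+}{V_y^-}\leq n\cA(S)+C\#S$, and:
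\[
\sum_yv_y\Big(1+\ln_+\frac{\#S}{V_y^+}\Big)^{\frac1\eta}\leq\int_0^{C\#S}\Big(1+\ln_+\frac{\#S}x\Big)^{\frac1\eta}dx=\#S\int_0^C\Big(1+\ln_+\frac1x\Big)^{\frac1\eta}dx.
\]
Taking $2n(n+1)\eta=\frac\kappa{20}$, the second terms add up to at most $\frac\kappa{20}\cA(S)+C\#S$.

\subparagraph*{Conclusion of the proof.}
The total cost is at most $\frac\kappa{10}\cA(S)+C_a\#S+C_Q\cV$. We have $\cA(S)\leq\Theta$ and $\#S\leq C\Theta/T$, so the result holds if $T$ is large.
\end{proof}

\subsection{Modification of the section}\label{subsec modif}

We resample the pieces near $S$, change the signs of some of the others, and add a barrier. The barrier has to dominate the pieces near the boundary of the resampled region. We first place this boundary where the pieces are small.

\subparagraph*{Choice of the boundary.}
By~\eqref{eq budget}, $W(P)\leq C\Theta$. Averaging over $k\in\{R,\dots,2R\}$, we find $k$ in this set such that $\sum_{x\in P}w_x^2e^{-2c_0|\rho(x,S)-k|}\leq C\Theta/R$. We take the least such $k$, and we set $N=S^k$ and:
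\[
m_x=1+\big\lfloor w_xe^{-c_0|\rho(x,S)-k|}\big\rfloor\quad\text{for }x\in P,\qquad u(z)=\sum_{x\in P}m_xe^{-a\rho(x,z)}.
\]
The function $\ln u$ is $a$-Lipschitz. Since $R\geq T$, we have:
\begin{equation}\label{eq m}
\sum_{x\in P}m_x^2\leq C\,\frac\Theta T\qquad\text{and}\qquad\int_Mu^2\leq C_a\frac\Theta T.
\end{equation}
For $x\in P$ we have $m_x\leq1+w_x$ and $\rho(x,z)\geq\rho(z,S)-3R$. So~\eqref{eq tempered} gives:
\begin{equation}\label{eq u}
u(z)\leq C_R\,e^{-a\rho(z,S)/2}\qquad\text{if }\rho(z,S)\geq2.
\end{equation}

\subparagraph*{Choice of the signs.}
Since $\Gamma$ and $\Sigma$ belong to $\cH$, they are defined by transverse smooth sections $f_\Gamma$ and $f_\Sigma$ of $\R(\EL)$. Let $\sigma\in\{\pm1\}$ be the sign of $f_\Gamma f_\Sigma$. It is locally constant outside $\Gamma\cup\Sigma$, hence on $\{\rho(\cdot,S)>1\}$. On $U$, the function $s/f_\Gamma$ is continuous and does not vanish. So $\theta=\sigma s/|s|$ extends to a continuous unit section over $U\setminus\Sigma$, which changes sign across $\Sigma$. Let $b$ be the barrier associated with $(\Sigma,U,\theta,u)$ by Lemma~\ref{lem barrier}.

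\subparagraph*{The new section.}
By Lemma~\ref{lem pieces}, there is a constant $w_*$ such that $\P(w_x\leq w_*)\geq\frac12$ for all $x$. We call a family $(\tilde\xi_x)_{x\in N}$ in $\RH$ \emph{small} if $[\tilde\xi_x]\leq w_*e^{-4c_0\rho(x,\cdot)}$ for all $x\in N$. For such a family, we set:
\begin{equation}\label{eq s tilde}
\tilde s=\sum_{x\notin N}\sigma(x)\xi_x+\sum_{x\in N}\tilde\xi_x.
\end{equation}

\begin{lem}\label{lem error}
Define $e=\tilde s$ on $\{\rho(\cdot,S)\leq k\}$ and $e=\tilde s-\sigma s$ on $\{\rho(\cdot,S)>k\}$. On each of these two sets, we have $[e]\leq C_2u$, where $C_2$ depends only on $(\X,\mathcal E,\mathcal L)$.
\end{lem}

\begin{proof}
Since $m_x\geq1$, the pieces $\tilde\xi_x$ contribute at most $w_*u$. A piece $\xi_x$ appears in $e$ at a point $z$, with a coefficient of size at most $2$, in only two cases. In the first case, $k$ lies between $\rho(x,S)$ and $\rho(z,S)$. In the second case, both distances exceed $k$ and $\sigma(x)\neq\sigma(z)$. Then either $x$ and $z$ lie in different components of $M$, or every path between them meets $\{\rho(\cdot,S)\leq1\}$, so that $\rho(x,z)\geq\rho(x,S)-1$. In both cases:
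\[
\rho(x,z)\geq|\rho(x,S)-k|.
\]
If $x\in P$, this gives $[\xi_x](z)\leq m_xe^{-3c_0\rho(x,z)}$, and these terms add up to at most $u(z)$. If $x\notin P$, it gives $\rho(x,S)\leq3\rho(x,z)$, hence $\rho(z,S)\leq4\rho(x,z)$. By~\eqref{eq tempered 2}, we then have $[\xi_x](z)\leq e^{-c_0\rho(x,z)}e^{-c_0\rho(z,S)/2}$. These terms add up to at most $Ce^{-a\rho(z,S)}\leq Cu(z)$.
\end{proof}

\begin{lem}\label{lem new zero set}
Let $A=C_2/a$. For every small family, the section $s'=\tilde s+Ab$ vanishes transversally. Its zero set $Z'$ belongs to $\cN(\Sigma)$ and satisfies:
\[
|Z'|\leq|Z|-(1-\gamma)|\Gamma|+(1+\gamma)|\Sigma|.
\]
\end{lem}

\begin{proof}
We examine three regions. For $Q$ large, we have $B(z,1/a)\subset U$ whenever $\rho(z,S)\leq r_0+1$, so that Lemma~\ref{lem barrier} applies in the first two.

\subparagraph*{The region $\rho(\cdot,S)\leq k$.}
Here $s'/A=b+e/A$ and $[e/A]\leq au$. This region contains the unit tube around $\Sigma$. By Lemma~\ref{lem barrier}, the zeros of $s'$ in it form a normal graph over $\Sigma$, with volume element within a factor $1\pm\frac\gamma2$ of that of $\Sigma$.

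\subparagraph*{The region $k<\rho(\cdot,S)\leq r_0+1$.}
Outside the first region, we have $s'=\sigma s+p$ with $p=Ab+e$. Here $\theta\sigma s>0$ and $\theta p\geq A(1-a)u>0$. So $\sigma s+\tau p$ does not vanish for any $\tau\in[0,1]$.

\subparagraph*{The region $\rho(\cdot,S)\geq r_0+1$.}
This region is covered by the balls $B(y,1)$ with $y\in\Lambda$ and $\rho(y,S)\geq r_0$. For such a $y$, either $q_y<Q$, or $L\ln q_y<\rho(y,S)$ by (G2). In both cases $q_y\leq e^{\rho(y,S)/L}$. Since $[p]\leq C_au$ and $a/2=6/L$, Equation~\eqref{eq u} gives:
\[
q_y^3\max_{B(y,4)}[p]\leq C_R\,e^{-3\rho(y,S)/L}\leq C_RQ^{-3}.
\]
For $Q$ large, Lemma~\ref{lem local} applies to the perturbations $\tau\sigma p$. Hence the zero sets of $\sigma s+\tau p$ in $\{\rho(\cdot,S)>k\}$ form a smooth isotopy, from $Z\setminus\Gamma$ to the remaining part of $Z'$.

In $B(y,1)$, this moving hypersurface is empty unless $y$ is nodal. Its volume and curvature there are at most $Cq_y$, and its normal velocity is at most $2q_y|p|$. Besides, by (G3), every nodal point $y\notin S$ satisfies $e^{-\rho(y,S)/L}\leq Q^{-2}V(S)/\#S$. By the first variation formula, both the change of volume and the volume swept out are at most:
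\[
C_R\sum_{y\notin S,\ y\text{ nodal}}e^{-3\rho(y,S)/L}\leq C_R\frac{V(S)}{Q^2\#S}\sum_{y\in\Lambda}e^{-2\rho(y,S)/L}\leq C_R\frac{V(S)}{Q^2}.
\]
By~\eqref{eq V} and~\eqref{eq Gamma}, this is at most $\frac\gamma2\min(|\Gamma|+|\Sigma|,\lambda^n)$ for $Q$ large.

\subparagraph*{Conclusion of the proof.}
We obtain $|Z'|\leq(1+\frac\gamma2)|\Sigma|+|Z|-|\Gamma|+\frac\gamma2(|\Gamma|+|\Sigma|)$, which implies the volume bound. Moreover, $\lambda^n\cF(Z',\Sigma)$ is at most the sum of three volumes: that of the unit tube around $\Sigma$, the volume swept out, and that of a region bounded by $Z\setminus\Gamma$. Using $|\Sigma|\leq Ca\lambda^n$ and~\eqref{eq small components}, each of them is at most $C\gamma\lambda^n$. Thus $Z'\in\cN(\Sigma)$ for a suitable $C_0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop surgery}}\label{subsec cost}

Let $\mathcal T$ be the set of sections whose zero set satisfies the conditions on the right-hand side of~\eqref{eq surgery}. Given $i$ and $j$, we record the data:
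\[
\omega=\big(S,\ k,\ (m_x)_{x\in P},\ (\sigma(x))_{x\notin N},\ \theta\big).
\]
They determine $N$ and $b$. Let $E_\omega$ be the event that $|Z|\leq t$ and that the construction produces $i$, $j$ and $\omega$.

\subparagraph*{Number of possible data.}
Fix $S$. There are $R+1$ choices for $k$. By~\eqref{eq m}, the positive integers $m_x$ have sum at most $C\Theta/T$, which leaves at most $2^{C\Theta/T}$ choices. There are at most two choices for $\theta$ on each component of $U$, and each such component meets $S$. Finally, following minimizing geodesics towards $S$, we see that the signs $(\sigma(x))_{x\notin N}$ are determined by the values of $\sigma$ on $S^5\setminus S^2$. By~\eqref{eq budget} and Lemma~\ref{lem counting}, the number of possible $\omega$ is at most:
\begin{equation}\label{eq data}
\exp\Big(\frac\kappa4\Theta+C\frac\Theta T+C_Q\cV\Big).
\end{equation}

\subparagraph*{Gain from resampling.}
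Fix $\omega$. Let $G_\omega$ be the set of values of $(\xi_x)_{x\notin N}$ given which $E_\omega$ has positive conditional probability. These values satisfy~\eqref{eq tempered 2}, and $\cA(S)\geq j$ on $E_\omega$. By Lemma~\ref{lem action} and Markov's inequality:
\begin{equation}\label{eq gain}
\P(E_\omega)\leq C^{\#N}e^{-\kappa j}\,\P(G_\omega).
\end{equation}

\subparagraph*{Cost of the barrier.}
Let $(\tilde\xi_x)_{x\in N}$ be an independent copy of $(\xi_x)_{x\in N}$. Define $\tilde s$ by~\eqref{eq s tilde}, with the deterministic signs recorded in $\omega$. Then $\tilde s$ has the same distribution as $s$. Let $\tilde G$ be the event that $(\xi_x)_{x\notin N}\in G_\omega$ and $(\tilde\xi_x)_{x\in N}$ is small. By independence, $\P(\tilde G)\geq2^{-\#N}\P(G_\omega)$.

On $\tilde G$, the pieces outside $N$ can be completed into a configuration in $E_\omega$, to which Section~\ref{subsec modif} applies. By Lemma~\ref{lem new zero set}, we have $\tilde s+Ab\in\mathcal T$. Using the $w_y$ of this configuration, Lemma~\ref{lem barrier} and the Cauchy--Schwarz inequality give:
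\[
|\langle\tilde s,b\rangle|\leq C\sum_{x\in P}\sum_{y\in\Lambda}m_x(1+w_y)e^{-a\rho(x,y)}\leq C_a\Big(\sum_{x\in P}m_x^2\Big)^{\frac12}\Big(\sum_{y\in\Lambda}(1+w_y)^2e^{-a\rho(y,P)}\Big)^{\frac12}.
\]
By~\eqref{eq budget}, the last sum is at most $C_a\Theta$. Then~\eqref{eq m} yields $|\langle\tilde s,Ab\rangle|+\frac12\|Ab\|^2\leq C_a\Theta/\sqrt T$ on $\tilde G$. The ratio of the Gaussian densities at $f$ and at $f+Ab$ is $\exp(\langle f,Ab\rangle+\frac12\|Ab\|^2)$. Hence:
\begin{equation}\label{eq cost}
2^{-\#N}\P(G_\omega)\leq\P(\tilde G)\leq e^{C_a\Theta/\sqrt T}\,\P(s\in\mathcal T).
\end{equation}

\subparagraph*{Conclusion of the proof.}
By~\eqref{eq Gamma} and~\eqref{eq budget}, both $\varrho(\Gamma)$ and $\#N$ are at most $C\Theta/T$. We combine \eqref{eq data}, \eqref{eq gain} and~\eqref{eq cost}. The contribution of a given $j$ to the left-hand side of~\eqref{eq surgery} is at most:
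\[
\exp\Big(-\kappa j+\frac\kappa4\Theta+C_a\frac\Theta{\sqrt T}+C_Q\cV\Big)\P(s\in\mathcal T).
\]
We choose $T$ so large that $C_a/\sqrt T\leq\kappa/4$. Since $\Theta=j+C_1\cV$, this contribution is at most $e^{-\kappa j/2+C_Q\cV}\,\P(s\in\mathcal T)$. Summing over $j\in\mathbb N$ proves~\eqref{eq surgery}.\qed

\section{Proof of the main results}\label{sec proofs}

In Section~\ref{subsec ratio}, we show that freeing volume yields a large gain in probability. We prove Theorems~\ref{thm main} and~\ref{thm sym} in Section~\ref{subsec main}, Theorem~\ref{thm ldp} in Section~\ref{subsec ldp} and Corollary~\ref{cor kostlan} in Section~\ref{subsec kostlan}. We write $h=\lambda^{n-1}=d^{\frac{n-1}2}$. A fixed hypersurface of $M$ has reach at least $1/a$ for $d$ large, since the metric is rescaled.

\subsection{The entropy of the bubbles}\label{subsec ratio}

Let $\cU$ be regular, let $\mu=\m(\cU)$ and let $\eta\in(0,1)$. We choose $\Sigma_0\in\cH\cap\mathring\cU$ such that $\Vol(\Sigma_0)\leq\mu+\eta$. We then choose $\gamma\leq\eta/(2\mu+2)$ so small that:
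\begin{itemize}
\item the flat ball of center $\Sigma_0$ and radius $2C_0\gamma$ is contained in $\cU$;
\item every cycle within flat distance $C_0\gamma$ of $\cU$ has area at least $\mu-\eta$.
\end{itemize}
The second condition can be met because the sublevel sets of $\Area$ are compact. Let $a$ and $C_*$ be given by Proposition~\ref{prop surgery}. Whatever the hypersurface $\Sigma$ in this proposition, if $Z\in\cU$ then $\lfloor|\Gamma|\rfloor\geq i_0$, where $i_0=\lfloor(\mu-\eta)_+h\rfloor$.

Let $C_3$ be an upper bound, independent of $d$, for the volume of a geodesic sphere of radius $2/a$. We set $k=\lceil\eta h/(2C_3)\rceil$ and:
\[
\Delta=(1+\gamma)(|\Sigma_0|+C_3k)-(1-\gamma)i_0,\qquad F(t)=\P(Z\in\cU,\ |Z|\leq t).
\]
For $d$ large, $0\leq\Delta\leq4\eta h$. When $\alpha=0$ and $\cU=\cZ$, we also allow the choice $\Sigma_0=\emptyset$ and $k=1$, for which $i_0=0$ and $\Delta=O(1)$. For both choices, $i_0+|\Sigma_0|+\Delta=O(k)$.

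\begin{lem}\label{lem ratio}
For every $\beta\geq2C_*+2$ there exists $\epsilon>0$ such that, for $d$ large and all $t'\leq t\leq\epsilon\lambda^n$:
\[
F(t')\leq e^{-\beta(t-t'-\Delta)}F(t).
\]
\end{lem}

\begin{proof}
We may assume that $F(t)>0$. Since $F$ is non-decreasing and right-continuous, $x\mapsto e^{-\beta x}F(x)$ attains its maximum on $(-\infty,t]$ at some point $t_*$, and $F(t_*)>0$. It is enough to prove that $t_*>t-\Delta$, because $F(t')\leq e^{-\beta(t_*-t')}F(t_*)$ and $F(t_*)\leq F(t)$. Assume on the contrary that $t_*+\Delta\leq t$.

Let $Y$ be a set of at least $\lambda^n/C_a$ points of $M$, at distance at least $10/a$ from one another and from $\Sigma_0$. For $J\subset Y$ of cardinality $k$, let $\Sigma_J$ be the union of $\Sigma_0$ and of the spheres of radius $2/a$ centered on $J$. Then $\Sigma_J\in\cH$ has reach at least $1/a$, and $\cF(\Sigma_J,\Sigma_0)=O(\lambda^{-1})$. In particular $\cN(\Sigma_J)\subset\cU$ for $d$ large. We apply~\eqref{eq surgery} to $\Sigma_J$ with $i=i_0+l$, and we sum over $l$:
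\[
F(t_*)\leq e^{O(k)}\sum_{l\geq0}e^{C_*l}\ \P\Big(|Z|\leq t_*+\Delta-\frac l2,\ Z\in\cN(\Sigma_J)\Big).
\]

The spheres centered on $Y$ have volume at least $2$, and their unit neighborhoods are disjoint. If $|Z|\leq\epsilon\lambda^n$, at most $\epsilon\lambda^n$ of these neighborhoods contain a part of $Z$ of volume at least $1$. So the proportion of the sets $J$ such that $Z\in\cN(\Sigma_J)$ is at most $(C_a\epsilon)^k$. Averaging over $J$ and using the maximality of $t_*$, we obtain:
\[
F(t_*)\leq(C_a\epsilon)^ke^{O(k)}\sum_{l\geq0}e^{C_*l}F\Big(t_*+\Delta-\frac l2\Big)\leq2(C_a\epsilon)^ke^{O(k)+\beta\Delta}F(t_*).
\]
Since $\Delta=O(k)$, this is a contradiction if $\epsilon$ is small enough, independently of $d$.
\end{proof}

\subsection{Proof of the variational principle and of symmetry breaking}\label{subsec main}

\begin{proof}[Proof of Theorem~\ref{thm main}]
By compactness, we can choose $\eta\leq\delta/(21+2C_0)$ with the following property: every cycle of area at most $\mu+21\eta$ within flat distance $C_0\eta$ of $\cU$ is within flat distance $\delta/2$ of a minimizer of $\Area$ on $\overline\cU$. We use the notation of Section~\ref{subsec ratio}, and we set $t=vh$.

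Apply Lemma~\ref{lem barrier} to $\Sigma_0$, with $U=M$ and $u=1$. For $d$ large, it provides a non-empty open set of sections whose zero sets lie in $\cU$ and have volume at most $(\mu+\delta)h$. So $F(t)>0$ if $v\geq\mu+\delta$.

Let $\Gamma$ be given by Proposition~\ref{prop surgery} for $\Sigma_0$. Let $\beta$ be large, and let $\epsilon$ be given by Lemma~\ref{lem ratio}. If $\Vol(\Gamma)>\mu+21\eta$, then $\lfloor|\Gamma|\rfloor=i_0+l$ with $l\geq20\eta h\geq5\Delta$. By~\eqref{eq surgery} and Lemma~\ref{lem ratio}:
\begin{align*}
\P\big(|Z|\leq t,\ \Vol(\Gamma)>\mu+21\eta\big)&\leq e^{O(h)}\sum_{l\geq20\eta h}e^{C_*l}F\Big(t+\Delta-\frac l2\Big)\\
&\leq e^{O(h)}\sum_{l\geq20\eta h}e^{(C_*-\beta/10)l}\,F(t),
\end{align*}
where $O(h)$ does not depend on $\beta$. Lemma~\ref{lem ratio} also gives $F(t-21\eta h)\leq e^{-17\beta\eta h}F(t)$. For $\beta$ large enough, the sum of these two bounds is at most $e^{-h}F(t)$.

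This proves the first item with the required conditional probability. The second item is part of Proposition~\ref{prop surgery}. The third one follows from $\cF(Z,\Gamma)\leq C_0\eta$ and from the choice of $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm sym}]
The conditioning event has positive probability, since Lemma~\ref{lem barrier} with $\Sigma=\emptyset$, $U=M$ and $u=1$ gives a section without real zeros. The only minimizer of $\Area$ on $\cZ$ is the empty cycle. So the statement about the sign is the third item of Theorem~\ref{thm main}.

For the other statement, we use Section~\ref{subsec ratio} with $\cU=\cZ$, $\Sigma_0=\emptyset$, $k=1$ and $\beta=2C_*+2$. For $t=vh$, Equation~\eqref{eq surgery} and Lemma~\ref{lem ratio} give:
\[
\E\big[e^{\varrho(\Gamma)}\mathbf 1_{|Z|\leq t}\big]\leq\sum_{i\geq0}e^{C_*(1+i)}F\Big(t-\frac i2\Big)\leq2e^{C_*+\beta\Delta}F(t).
\]
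Here $\Delta=O(1)$. By Markov's inequality, the conditional probability that $\varrho(\Gamma)>\ln d$ is $O(d^{-1})$. The components of $Z\setminus\Gamma$ are always microscopic.
\end{proof}

\subsection{Proof of the Large Deviation Principle (Theorem~\ref{thm ldp})}\label{subsec ldp}

Fix $\Sigma\in\cH$ and $\gamma\in(0,\frac12)$. We integrate~\eqref{eq surgery} against $\beta e^{-\beta t}dt$ over $\R$, which gives:
\[
\E\big[e^{-\beta|Z|}\mathbf 1_{\lfloor|\Gamma|\rfloor=i}\big]\leq e^{C_*(1+i+|\Sigma|)-\beta((1-\gamma)i-(1+\gamma)|\Sigma|)}\ \E\big[e^{-\beta|Z|}\mathbf 1_{Z\in\cN(\Sigma)}\big].
\]
Let $\cU$ be a non-empty Borel set, and let $\mu_\gamma$ be the infimum of $\Area$ on its closed $C_0\gamma$-neighborhood. If $Z\in\cU$, then $|\Gamma|\geq\mu_\gamma h$. Summing over $i\geq\lfloor\mu_\gamma h\rfloor$, we obtain for $\beta\geq2C_*+2$:
\begin{equation}\label{eq ldp}
\P_{d,\beta}(Z\in\cU)\leq\exp\Big(-\beta h\big((1-\gamma)\mu_\gamma-(1+\gamma)\Vol(\Sigma)\big)+O(h+\beta)\Big)\,\P_{d,\beta}(Z\in\cN(\Sigma)).
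\end{equation}
Since $n\geq2$, the error term is $o(\beta h)$ as $\beta,d\to+\infty$.

For the upper bound, we bound the last probability by $1$. As $\gamma\to0$, we have $\mu_\gamma\to\m(\overline\cU)$ by compactness. It remains to let $\Vol(\Sigma)\to\m(\cZ)$.

For the lower bound, let $\Sigma\in\cH\cap\mathring\cU$, and let $\gamma$ be so small that $\cN(\Sigma)\subset\cU$. We apply~\eqref{eq ldp} with $\cZ$ in place of $\cU$, so that its left-hand side equals $1$. This gives:
\[
\liminf_{\beta,d\to+\infty}\frac{\ln\P_{d,\beta}(Z\in\cU)}{\beta h}\geq(1-\gamma)\m(\cZ)-(1+\gamma)\Vol(\Sigma).
\]
We conclude by letting $\gamma\to0$, and then $\Vol(\Sigma)\to\m(\mathring\cU)$.\qed

\subsection{Proof of Corollary~\ref{cor kostlan}}\label{subsec kostlan}

Since $v_d\to+\infty$ and $v_d=o(\sqrt d)$, Theorem~\ref{thm main} applies for every $\delta>0$ when $d$ is large. We only have to identify the minimizers.

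If $d$ is odd, a cycle in $\cZ$ lifts to the boundary of a subset of $\mathbb S^n$ that the antipodal map exchanges with its complement. This subset has half the volume of the sphere. By the spherical isoperimetric inequality, the minimizers are exactly the hyperplanes. The conditioned distribution is invariant under the orthogonal group, so the limit hyperplane is uniform. Since $n\geq2$, two homologically non-trivial hypersurfaces intersect, so $Z_d$ has exactly one such component. It is not microscopic, hence it is contained in $\Gamma$. Its volume lies between $\Vol(\R P^{n-1})$ and $\Vol(\Gamma)$. This proves the first item.

The second item follows from Theorem~\ref{thm sym} and from the symmetry $s_d\mapsto-s_d$.

For the third item, let $\cU$ be the closed set of the cycles that bound a region of relative volume in $[\tau,1-\tau]$. Viana~\cite[Corollary~1.3]{Via} proved that the isoperimetric regions of $\R P^n$ are tubular neighborhoods of projective subspaces. Their boundaries are the smooth quadrics of the statement. The isoperimetric profile is continuous, so $\cU$ is regular. Every minimizer of $\Area$ on $\cU$ bounds an isoperimetric region, and we conclude by Theorem~\ref{thm main}.\qed

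\end{document}
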